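# ALGEBRAIZATION OF NC-MANIFOLDS AND THE GEOMETRY OF SMOOTH ALGEBRAS

Claude

*Autonomous unpublished manuscript*

**Contents**

1. Smooth algebras and families of projective modules.
2. Extension of $R$-bundles to the boundary.
3. The diagonal of a noncommutative Hilbert scheme.
4. Cohomology of representation varieties.
5. Zero-cycles and the algebraization problem.

Noncommutative geometry modelled on free algebras has two notions of a smooth affine space. One is formal. By a theorem of Kapranov [Ka], every smooth affine variety $Z$ has an NC-smooth thickening, unique up to isomorphism, whose functions are infinite series in commutators. The other is algebraic: a finitely generated algebra $R$ which is quasi-free in the sense of Schelter, Cuntz and Quillen [Sche] [CQ]. Following Kontsevich and Rosenberg [KR], we call such algebras *smooth*. The NC-completion of a smooth algebra $R$ is the thickening of ${\rm Spec}(R_{ab})$. More generally, all the schemes ${\rm Rep}_d(R)$ of $d$-dimensional representations are smooth and carry natural thickenings [KR] [LV].

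Call the thickening of $Z$ *algebraic* if it is the completion of a smooth algebra. By uniqueness, this just means that ${\cal O}(Z)\simeq R_{ab}$ for some smooth $R$. Which formal spaces are algebraic? No obstruction can come from commutator expansions, since the thickening always exists. Nor can one consult a list: the standard smooth algebras are built from curves and quivers, but no classification is known.

Our aim is to show that the varieties attached to an *arbitrary* smooth algebra obey the laws familiar from moduli of bundles on a curve. Let $Y$ be a component of ${\rm Rep}_d(R)$, for any $d\geq 1$, and let $X$ be a smooth projective model of $Y$. We prove the following.

1. The Albanese map induces an injection $CH_0(X)\to CH_0({\rm Alb}\,X)$, and every holomorphic form on $X$ comes from ${\rm Alb}\,X$ (Theorem 5.2.1).
2. The pure part of $H^\bullet_{GL_d}(Y,{\bf Q})$ is generated by tautological classes, which span Hodge structures of level at most one (Theorem 4.2.1). This is an analog of the theorem of Atiyah and Bott [AB].
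3. The component containing a module $M$ is determined by the numbers $\dim{\rm Hom}_R(P,M)$, where $P$ runs over finitely generated projective modules (Theorem 3.2.1).

The case $d=1$ gives strong stable birational obstructions to algebraization. For example, no affine variety stably birational to a K3 surface, or to a smooth hypersurface of general type and dimension $\geq 2$, has an algebraic thickening. To my knowledge, no birational obstruction was known before.

We obtain these results by expressing the diagonal as a Chern class. This method is due to Ellingsrud–Strømme [ES] and Beauville [Be], and was applied to quivers by King–Walter [KW]. The relevant bundle is the "double tangent bundle" of [KR]. McGerty and Nevins [MN1] [MN2] observed that for a noncompact moduli space it suffices to compactify one factor, and they constructed modular compactifications for quiver varieties and their multiplicative analogs. For an abstract smooth algebra there is no such compactification at hand. We replace it by a general extension theorem for families of projective modules, in the spirit of Langton [La] and Raynaud–Gruson [RG]. This is the main technical result of the paper.

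Section 1 collects the algebraic preliminaries. Section 2 proves the extension theorem (Theorem 2.1.1). In Section 3 we apply it to the diagonal and classify components. Section 4 treats cohomology, using cyclic homology. Section 5 treats zero-cycles, using straight lines in representation varieties, and returns to NC-manifolds.

## §1. Smooth algebras and families of projective modules.

**(1.1) Smooth algebras.** We work over $\bf C$. A variety is an integral quasi-projective scheme. Modules are left modules unless stated otherwise. Throughout, $R$ is a smooth algebra with generators $x_1,\dots,x_g$. Thus the bimodule $\Omega={\rm Ker}(R\otimes R\to R)$, generated by the $dx_i$, is projective.

For a commutative algebra $A$ put $R_A=R\otimes A$. For every $R_A$-module $N$ we have the exact sequence
$$0\to\Omega\otimes_RN\to R\otimes N\to N\to 0,\tag{1.1.1}$$
whose first term is a direct summand of $(R\otimes N)^g$. So if $N$ is projective (resp. flat) over $A$, it has projective (resp. flat) dimension $\leq 1$ over $R_A$. In particular, $R_k$ is hereditary for every field $k\supset{\bf C}$. The same holds for right modules.

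**(1.1.2) Proposition.** *If $A$ is noetherian, then $R_A$ is left and right coherent. If $A$ is the coordinate ring of a smooth affine variety, then finitely presented $R_A$-modules have projective dimension $\leq\dim A+1$.*

*Proof:* The first statement is a case of the theorem of Bondal and Zhdanovskiy ([BZ], Th. 5): a flat, relatively quasi-free algebra over a commutative noetherian ring is coherent. For the second, take a resolution by finitely generated free modules. Its $(\dim A)$-th syzygy is $A$-flat. By (1.1.1) the next syzygy is $R_A$-flat, and being finitely presented, it is projective. ∎

**(1.1.3) Lemma.** *Every finite subset of a projective $R_k$-module $L$ lies in a finitely generated direct summand.*

*Proof:* This is classical. Write $L$ as a summand of a free module $F$. The subset lies in the span $F_0$ of finitely many basis vectors. The image of $L$ in $F/F_0$ is projective. So $L\cap F_0$ is a summand of $L$, hence of $F$, hence of $F_0$. ∎

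**(1.2) Detecting modules.** Let $M$ be a finite-dimensional $R$-module. For a projective $R_k$-module $P$ put ${\rm rk}\,P=\dim_k(M^*\otimes_RP)$. We call $M$ *detecting* if, for every field $k\supset\bf C$, the equality ${\rm rk}\,P=0$ implies $P=0$.

**(1.2.1) Proposition.** *Let $J$ be the sum of all idempotent two-sided ideals of $R$ annihilating $M$, and let $\bar R=R/J$. Then:*

*(a) $\bar R$ is smooth and $M$ is a detecting $\bar R$-module.*

*(b) ${\rm Rep}_d(\bar R)$ is open and closed in ${\rm Rep}_d(R)$.*

*(c) The map $K_0(R)\to K_0(\bar R)$ is surjective.*

*Proof:* (a) We have $J=J^2$. A homomorphism $\bar R\to\Lambda/I$, with $I$ nilpotent, lifts to $R\to\Lambda$. The lift sends $J$ into every power of $I$, so it factors through $\bar R$. Thus $\bar R$ is smooth.

Let $P$ be a projective $\bar R_k$-module of rank 0, so ${\rm Hom}(P,M\otimes k)=0$. Its trace ideal $\tau$ is idempotent and annihilates $M\otimes k$. Let $\tau_0\subset\bar R$ be the smallest subspace with $\tau\subset\tau_0\otimes k$. It is an ideal annihilating $M$, and it is idempotent because $\tau=\tau^2\subset\tau_0^2\otimes k$. Its preimage in $R$ is then idempotent too, so it equals $J$. Hence $\tau=0$ and $P=\tau P=0$.

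(b) The matrix entries of the elements of $J$ generate an idempotent ideal in the noetherian ring ${\cal O}({\rm Rep}_d(R))$.

(c) Write a finitely generated projective $\bar R$-module as $\bar P=R^r/L$. From $JR^r\subset L$ we get $JL=JR^r$. So $L/JL={\rm Ker}(\bar R^r\to\bar P)$ is finitely generated. By (1.1.3) it equals $L_0/JL_0$ for a finitely generated summand $L_0$ of $L$. Thus $[\bar P]$ is the image of $[R^r]-[L_0]$. ∎

So when studying finitely many components of the ${\rm Rep}_d(R)$, we may assume that $R$ has a detecting module. We need this for the following version of Cohn's chain condition for free ideal rings [Co].

**(1.2.2) Lemma.** *Let $M$ be detecting. In a projective $R_k$-module, every ascending chain of submodules of bounded rank stabilizes.*

*Proof:* The union $L$ of the chain is projective. It has finite rank, because tensor products commute with direct limits. By (1.1.3) it has a finitely generated summand of the same rank. The complement has rank 0 and so vanishes. Thus $L$ is finitely generated. ∎

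**(1.3) $R$-bundles.** An *$R$-bundle* on a noetherian scheme $X$ is a quasi-coherent sheaf of $R\otimes{\cal O}_X$-modules which is locally a direct summand of a free module of finite rank. The dual ${\cal E}^\vee$ of an $R$-bundle is a bundle of right modules. A *family of modules* on $X$ is an ordinary vector bundle with an ${\cal O}_X$-linear action of $R$.

The kernel of a surjection from an $R$-bundle onto a sheaf $\cal Q$ is again an $R$-bundle in two cases: when $\cal Q$ is a family of modules, and when $\cal Q$ is an $R$-bundle on an effective Cartier divisor $E\subset X$. Indeed, in both cases $\cal Q$ is locally finitely presented of projective dimension $\leq1$. In the second case, the kernel commutes with any base change under which $E$ remains a Cartier divisor.

**(1.3.1) Lemma.** *On a variety $X$, every $R$-bundle $\cal E$ is a direct summand, in the derived category, of a bounded complex with terms $R\otimes V_i$, where the $V_i$ are vector bundles. In particular, if $X$ is projective, then $R\Gamma(X,{\cal E})$ is a perfect complex of $R$-modules. The same holds for right modules.*

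*Proof:* Using an ample line bundle, construct an exact sequence
$$0\to{\cal K}\to R\otimes V_N\to\dots\to R\otimes V_0\to{\cal E}\to0$$
with $N\geq\dim X$. Since $\cal E$ is locally projective, ${\rm Ext}^{N+1}({\cal E},{\cal K})=H^{N+1}(X,{\cal H}om({\cal E},{\cal K}))=0$. This gives the splitting. ∎

## §2. Extension of $R$-bundles to the boundary.

**(2.1) The extension theorem.** In this section $R$ has a detecting module, and points of schemes need not be closed. Every variety $X$ comes with a fixed nonempty smooth open subset $X^\circ$. An open subset $U\subset X$ is given $U^\circ=U\cap X^\circ$. We do not indicate pullbacks in the notation.

**(2.1.1) Theorem.** *Let $\gamma:{\cal G}\to{\cal F}$ be a morphism of $R$-bundles on $X$. Suppose that over $X^\circ$ it is factored as*
$${\cal G}\xrightarrow{\ \alpha\ }{\cal P}\xrightarrow{\ \beta\ }{\cal F},$$
*where $\cal P$ is an $R$-bundle on $X^\circ$. Then there is a sequence of blow-ups $X'\to X$, with centers outside $X^\circ$ and with $X'$ smooth, such that $\cal P$, $\alpha$ and $\beta$ extend to $X'$.*

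**(2.1.2) Remark.** Taking a flat closure does not work. Let $R={\bf C}\langle x_1,x_2\rangle$, and consider the one-dimensional module $x_1=1/t$, $x_2=0$ over ${\bf C}((t))$. Its left ideal is free of rank 2. But the intersection of this ideal with $R\otimes{\bf C}[[t]]$ reduces modulo $t$ to $R$, which has rank 1. So this intersection is not finitely generated, and we must look for a smaller, non-canonical extension.

**(2.2) Modifications.** Let $\varphi:{\cal E}\to{\cal F}$ be a morphism of $R$-bundles on $X$. Suppose given a closed subscheme $C\subset X$ disjoint from $X^\circ$, and a surjection $q:{\cal E}|_C\to{\cal Q}$ onto an $R$-bundle on $C$, such that $\varphi|_C$ factors through $q$. Let $X'$ be the blow-up of $C$, with exceptional divisor $E$. Put
$${\cal E}'={\rm Ker}({\cal E}_{X'}\to{\cal Q}_E)\otimes{\cal O}(E).$$
By (1.3) this is an $R$-bundle. It contains ${\cal E}_{X'}$ and coincides with it over $X^\circ$. The kernel above is mapped by $\varphi$ into ${\cal F}(-E)$, so $\varphi$ extends to $\varphi':{\cal E}'\to{\cal F}_{X'}$.

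We call $(X',\varphi')$ the *elementary modification* of $(X,\varphi)$ along $(C,q)$. A *modification* is the result of finitely many such steps. For $q={\rm Id}$ we get ${\cal E}'={\cal E}_{X'}$, and we speak of a *plain blow-up*.

We prove the following four statements together, for varieties $X$ of dimension $\leq n$.

**(A$_n$)** *Let $\psi:{\cal G}\to{\cal F}$ be a morphism of $R$-bundles with ${\rm Im}\,\psi\subset{\rm Im}\,\varphi$ over $X^\circ$. Then ${\rm Im}\,\psi\subset{\rm Im}\,\varphi'$ everywhere on some modification of $(X,\varphi)$.*

**(B$_n$)** *Theorem 2.1.1 holds.*

**(C$_n$)** *Let $q:{\cal E}|_{X^\circ}\to{\cal Q}$ be a surjection onto an $R$-bundle, through which $\varphi|_{X^\circ}$ factors. Then, on some modification, $q$ extends to a surjection of ${\cal E}'$ onto an $R$-bundle, through which $\varphi'$ factors.*

**(D$_n$)** *Let $U\subset X$ be open and let $U'$ be a modification of $(U,\varphi)$. Then there are a modification $(X',\varphi')$ of $(X,\varphi)$ and a morphism $X'|_U\to U'$ over $U$ such that, on $X'|_U$, the bundle ${\cal E}'$ and the map $\varphi'$ are pulled back from $U'$.*

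Statement (A$_0$) is trivial. We show that (A$_n$) implies (B$_n$) and (C$_n$), that (C$_n$) implies (D$_{n+1}$), and that (D$_n$) implies (A$_n$).

**(2.3) The first three implications.**

**(2.3.1) Lemma.** *(A$_n$) implies (B$_n$).*

*Proof:* By Hironaka's theorem we may assume that $X$ is smooth and that $X-X^\circ$ is the support of an effective divisor $\Delta$. A morphism of $R$-bundles defined over $X^\circ$ extends to $X$ after twisting its source by ${\cal O}(-N\Delta)$, $N\gg0$.

We first extend $\cal P$. Choose a presentation of ${\cal P}^\vee$ by sums of sheaves $R\otimes{\cal O}(i)$ and extend it to $X$. By (1.1.2) it can be continued to a finite resolution by bundles of right modules. Dualizing, we get a complex of $R$-bundles ${\cal E}^0\to\dots\to{\cal E}^m$ on $X$ which resolves $\cal P$ over $X^\circ$.

If $m>0$, apply (A$_n$) to the last differential, with $\psi={\rm Id}$. This makes the differential surjective, at the cost of blowing up and enlarging ${\cal E}^{m-1}$. Its kernel is then an $R$-bundle, so we can shorten the complex. After $m$ steps we have an extension ${\cal P}_0$ of $\cal P$.

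After twisting we may assume that $\beta$ extends to ${\cal P}_0$. Choose $N\geq 0$ such that $\alpha$ extends to ${\cal G}\to{\cal P}_1={\cal P}_0(N\Delta)$. Apply (A$_n$) to
$$\varphi=({\rm incl},\beta):{\cal P}_0\to{\cal P}_1\oplus{\cal F},\qquad\psi=(\alpha,\gamma):{\cal G}\to{\cal P}_1\oplus{\cal F}.$$
The resulting $\varphi':{\cal P}'\to{\cal P}_1\oplus{\cal F}$ is injective, since it is so over $X^\circ$. Its image contains that of $\psi$, so $\psi$ factors through ${\cal P}'$. This is the required factorization. Finally, we resolve singularities. ∎

**(2.3.2) Lemma.** *(A$_n$) and (B$_n$) imply (C$_n$).*

*Proof:* By (B$_n$), the factorization ${\cal E}\to{\cal Q}\to{\cal F}$ extends after plain blow-ups. Now apply (A$_n$) to $q$ and $\psi={\rm Id}_{\cal Q}$. Since $\varphi$ factors through $q$, a modification for $q$ is also one for $\varphi$. ∎

**(2.3.3) Lemma.** *(C$_n$) implies (D$_{n+1}$).*

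*Proof:* The data $(C,q)$ can be pulled back along modifications, and by (1.3) the modified bundle is then pulled back too. So, by induction on the number of steps, it suffices to treat one elementary modification $(C,q)$ of $U$. After plain blow-ups of $X$, we may assume that $U$ is smooth and that $C$ is a sum of smooth irreducible divisors in $U$, possibly repeated.

Suppose $C=D+C_2$, with local equations $t_1$ for $D$ and $t_2$ for $C_2$. Then the modification along $(C,q)$ is the modification along $(D,q|_D)$, followed by the one along $(C_2,q_2)$, where
$$q_2(u/t_1)=q(u)/t_1\in{\cal Q}/t_2{\cal Q}\qquad\hbox{for }q(u)\in t_1{\cal Q}.$$
So it is enough to show that, when $C=D$ is a smooth irreducible divisor, the given modification is the restriction of a modification of $X$.

Apply (C$_n$) to the closure $\bar D\subset X$, with $\bar D^\circ=D$. Each step of the resulting sequence is also an elementary modification of $X$, with center disjoint from $U$. By (1.3), performing it on $X$ induces the original step on the strict transform of $\bar D$. At the end $q$ is extended over the whole strict transform, and we modify along it. ∎

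**(2.4) Termination.** It remains to deduce (A$_n$) from (D$_n$). Fix $\varphi$ and $\psi$ as in (A$_n$). For a modification $(X',\varphi')$, let $\Sigma(X')\subset X'$ be the support of
$$({\rm Im}\,\varphi'+{\rm Im}\,\psi)/{\rm Im}\,\varphi'.$$
It is closed and disjoint from $X^\circ$. Under a further modification $X''\to X'$, the set $\Sigma(X'')$ maps into $\Sigma(X')$. We want to make it empty.

For a point $b\in X'$ put
$$L_b={\rm Im}(\varphi'\otimes k(b))\subset{\cal F}\otimes k(b).$$
The rank of $L_b$ is at most the rank of the generic fiber of $\cal E$. If $b$ lies over $\eta\in X$, then $L_b\supset L_\eta\otimes k(b)$, where $L_\eta$ is defined by $\varphi$. The next lemma makes this inclusion strict.

**(2.4.1) Lemma.** *Let $\pi:X'\to X$ be a modification, and let $\eta$ be the generic point of a component of $\pi(\Sigma(X'))$. There are a neighborhood $U$ of $\eta$ and an elementary modification $X''$ of $X'|_U$ such that $L_b\neq L_\eta\otimes k(b)$ for all $b\in\Sigma(X'')$ lying over $\eta$.*

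*Proof:* All the data are finitely presented and can be spread out, so we may work over the local ring $(O,{\bf m})$ of $\eta$. Here $\Sigma(X')$ lies in the closed fiber, so for some $a\geq 1$
$${\bf m}^a\,{\rm Im}\,\psi\subset{\rm Im}\,\varphi'.\tag{2.4.2}$$
Put $\bar O=O/{\bf m}^a$. The module $L_\eta$ is projective, so ${\cal E}\otimes k(\eta)$ has a direct summand mapping isomorphically onto it. Lift this summand to a summand $P$ of ${\cal E}\otimes\bar O$.

The map $\sigma=\varphi|_P:P\to{\cal F}\otimes\bar O$ is a map of free $\bar O$-modules which is injective modulo $\bf m$. As $\bar O$ is Artinian, we get a decomposition of $\bar O$-modules
$${\cal F}\otimes\bar O=\sigma(P)\oplus N,$$
with $\sigma$ injective and $N$ free. Choose a basis of $N$.

Let $C$ be the closed subscheme of $X'\otimes\bar O$ on which all $N$-coordinates of $\varphi'$ vanish. Over $C$ we have $\varphi'=\sigma q$ for a unique $q:{\cal E}'|_C\to P\otimes{\cal O}_C$. This $q$ is surjective, being split by $P\to{\cal E}\to{\cal E}'$. Let $(X'',\varphi'')$ be the modification along $(C,q)$.

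Let $b\in X''$ lie over $\eta$. If $b$ does not lie over $C$, then some $N$-coordinate of $\varphi'$ is nonzero at $b$, so $L_b\neq L_\eta\otimes k(b)$.

Suppose that $b$ lies over $C$, and let $t$ be a local equation of the exceptional divisor. The ideal $(t)\subset{\cal O}_b$ is generated by ${\bf m}^a$ and the $N$-coordinates of $\varphi'$. Since $\sigma$ is split over $\bar O$, the condition $q(u)=0$ is equivalent to $\varphi'(u)\in t{\cal F}$. Hence, at $b$,
$${\rm Im}\,\varphi''=\{f\in{\cal F}:\ tf\in{\rm Im}\,\varphi'\}.\tag{2.4.3}$$
There are two cases.

If ${\bf m}^a{\cal O}_b=(t)$, then (2.4.2) and (2.4.3) give ${\rm Im}\,\psi\subset{\rm Im}\,\varphi''$ at $b$. So $b\notin\Sigma(X'')$.

Otherwise ${\bf m}^a{\cal O}_b\subset t\,{\bf m}_b$. Then for some local section $u$ of ${\cal E}'$, one of the $N$-coordinates of $\varphi'(u)$ is $t$ times a unit. Subtracting from $u$ a lift of a section of $P\otimes{\cal O}$, we may assume that the $\sigma(P)$-component of $\varphi'(u)$ vanishes modulo ${\bf m}^a$. Then $\varphi'(u)=tf$, where $f$ has a nonzero $N$-coordinate at $b$. By (2.4.3), the value of $f$ at $b$ lies in $L_b$. It does not lie in $L_\eta\otimes k(b)$. ∎

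Let $X\to S$ be a morphism of varieties and $\xi\in S$. We call $X$ *obstructed over $\xi$* if:

(i) $\xi$ lies in the image of $\Sigma(X')$ for every modification $X'$;

(ii) no proper generization of $\xi$ lies in the image of $\Sigma(X)$.

**(2.4.4) Lemma.** *Assume (D$_n$), and let $X$, of dimension $\leq n$, be obstructed over $\xi$. Then there are a point $\eta\in\Sigma(X)$ over $\xi$ and a modification $X_1$ of a neighborhood of $\eta$ such that $X_1$ is obstructed over $\eta$, and $L_b\supsetneq L_\eta\otimes k(b)$ for all $b\in\Sigma(X_1)$ over $\eta$.*

*Proof:* For a modification $\pi:X'\to X$, let $W(X')$ be the intersection of $\pi(\Sigma(X'))$ with the fiber $X_\xi$. By (i) it is a nonempty closed subset of this noetherian space. Choose $X'$ with $W(X')$ minimal, and let $\eta$ be the generic point of a component of $W(X')$.

By (ii), $\eta$ is the generic point of a component of $\pi(\Sigma(X'))$. Let $X_1$ be the variety $X''$ of (2.4.1). It satisfies (ii) over $\eta$.

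Suppose that (i) fails for $X_1$. Apply (D$_n$) to the open subset $X'|_U\subset X'$. We obtain a modification of $X'$ whose set $W$ is contained in $W(X')$ and does not contain $\eta$. This contradicts minimality. ∎

Now suppose that (A$_n$) fails for $X$. Then $X$ is obstructed over the point ${\rm Spec}\,{\bf C}$. Iterating (2.4.4), we get points $\eta_0,\eta_1,\dots$, each lying over the previous one, with
$$L_{\eta_i}\otimes k(\eta_{i+1})\subsetneq L_{\eta_{i+1}}.$$
Over the field $k=\bigcup k(\eta_i)$ this is a strictly ascending chain of submodules of bounded rank in the projective module ${\cal F}\otimes k$. This contradicts (1.2.2). So (D$_n$) implies (A$_n$), and the proof of Theorem 2.1.1 is complete. ∎

## §3. The diagonal of a noncommutative Hilbert scheme.

**(3.1) The graph as a Chern class.** From now on, points are closed points. The scheme ${\rm Rep}_d(R)$ is smooth, by the lifting property. Let $Y$ be one of its components.

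Let ${\rm Hilb}_{d,m}$ be Nori's scheme [No] of $d$-dimensional quotient modules of $R^m$. It is the free quotient by $GL_d$ of the open set in ${\rm Rep}_d(R)\times({\bf C}^d)^m$ where the $m$ vectors generate the module. We take $m\geq d$. Then $Y$ gives a smooth component $H_m(Y)$ of ${\rm Hilb}_{d,m}$, and $Y$ itself is an open subset of $H_d(Y)$. On ${\rm Hilb}_{d,m}$ we have the universal sequence
$$0\to{\cal I}\to R^m\otimes{\cal O}\to{\cal M}\to0.$$
By (1.3), $\cal I$ is an $R$-bundle. The tangent space at $h$ is ${\rm Hom}_R({\cal I}_h,{\cal M}_h)$.

Let $R_{\leq j}$ be the span of the monomials of length $\leq j$, and put $V=(R_{\leq d})^m$. The map $h\mapsto{\cal I}_h\cap V$ is a locally closed embedding of ${\rm Hilb}_{d,m}$ into the Grassmannian of subspaces of codimension $d$ in $V$. Indeed, every $d$-dimensional quotient has a basis coming from $(R_{\leq d-1})^m$. In the corresponding chart of the Grassmannian, the matrices of the $x_i$ and the $m$ vectors are regular functions of the coordinates.

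If $\cal P$ is an $R$-bundle on $X$ and $\cal M$ is a family of modules on $B$, we have the vector bundle
$$E={\cal H}om_R({\cal P},{\cal M})={\cal P}^\vee\otimes_R{\cal M}$$
on $B\times X$. For a single module $M$ we write $E_M$ for the resulting bundle on $X$.

**(3.1.1) Theorem.** *Suppose that $R$ has a detecting module. Let $H=H_m(Y)$ and $n=\dim H$. There are a smooth projective compactification $X$ of $H$ and an $R$-bundle $\cal P$ on $X$ with the following property. The bundle $E$ on ${\rm Hilb}_{d,m}\times X$ has a section whose zero scheme is the graph $\Gamma\subset H\times X$ of the inclusion. On $H\times X$ the rank of $E$ is $n$, so*
$$[\Gamma]=c_n(E)\in CH^n(H\times X).$$

*Proof:* Let $\bar H$ be the closure of $H$ in the Grassmannian, with tautological subbundle ${\cal S}\subset V\otimes{\cal O}$. Over $H$, the map $R\otimes{\cal S}\to R^m\otimes{\cal O}$ factors through $\cal I$. Theorem 2.1.1 gives $X\to\bar H$, an isomorphism over $H$, and a factorization
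$$R\otimes{\cal S}\to{\cal P}\to R^m\otimes{\cal O}_X$$
with ${\cal P}|_H={\cal I}$. The composition ${\cal P}\to R^m\otimes{\cal O}\to{\cal M}$ is a section of $E$.

Suppose that it vanishes at $(h,b)$. Then ${\cal S}_b\subset{\cal I}_h\cap V$. Both subspaces have codimension $d$, so $b$ and $h$ have the same image in the Grassmannian. Since $H$ is closed in ${\rm Hilb}_{d,m}$, we get $h\in H$ and $b=h$.

On $H\times H$ the zero scheme represents the condition ${\cal I}_b\subset{\cal I}_h$. So it is the diagonal, scheme-theoretically. The restriction of $E$ to the diagonal is the tangent bundle, which gives the rank. ∎

**(3.2) Connected components.**

**(3.2.1) Theorem.** *Let $R$ be any smooth algebra. Two $d$-dimensional modules $M,M'$ lie in the same component of ${\rm Rep}_d(R)$ if and only if*
$$\dim{\rm Hom}_R(P,M)=\dim{\rm Hom}_R(P,M')$$
*for all finitely generated projective $P$.*

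*Proof:* These dimensions are ranks of idempotent matrices, so they are locally constant.

Conversely, assume the equalities. By (1.2.1), applied to $M\oplus M'$, we may assume that $R$ has a detecting module; part (c) ensures that the equalities persist. Apply (3.1.1) to the component $Y$ of $M$, with $m=d$.

For a vector bundle $V$ on $X$ we have
$$R\Gamma(X,E_M\otimes V)=R\Gamma(X,{\cal P}^\vee\otimes V)\otimes^L_RM,$$
and the first factor is perfect by (1.3.1). Hence $\chi(E_M\otimes V)=\chi(E_{M'}\otimes V)$ for all $V$. By Riemann–Roch, ${\rm ch}(E_M)$ and ${\rm ch}(E_{M'})$ are numerically equivalent. So $E_{M'}$ has rank $n$, and
$$\deg c_n(E_{M'})=\deg c_n(E_M)=1.$$
Thus $E_{M'}$ has no nowhere vanishing section. By (3.1.1), this forces $M'\in Y$. ∎

In particular, the component semigroup of $R$, studied by Le Bruyn [LB], embeds into the group ${\rm Hom}(K_0(R),{\bf Z})$.

## §4. Cohomology of representation varieties.

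**(4.1) Tautological classes.** Let $\cal M$ be a family of modules on a smooth variety $B$, and let $\cal P$ be an $R$-bundle on a smooth projective variety $S$. Pairing ${\rm ch}_k(E)\in H^{2k}(B\times S,{\bf Q})$ with $H_j(S,{\bf Q})$, we get a pure Hodge substructure of $H^{2k-j}(B,{\bf Q})$. We call its elements *tautological classes*. The same definition applies in $GL_d$-equivariant cohomology.

Recall that a Hodge structure has *level $\leq1$* if all its types $(p,q)$ satisfy $|p-q|\leq1$. A polarizable one is then either a sum of Tate structures or a Tate twist of $H^1$ of an abelian variety.

**(4.1.1) Proposition.** *The component of ${\rm ch}(E)$ in $H^\bullet(B,{\bf C})\otimes H^{a,b}(S)$ vanishes for $|a-b|\geq2$. So the Hodge structures just defined have level $\leq1$.*

*Proof:* We use two standard facts about the mixed complex $C({\cal A})$ which computes the cyclic homology of a dg-category.

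(a) It is Morita invariant and satisfies the Künneth formula. There is a natural Chern character from $K_0({\cal A})$ to the negative cyclic homology $HN_0({\cal A})$. See [Lo] [Ke1].

(b) For a smooth variety $Z$, the mixed complex $C({\rm Perf}\,Z)$ is equivalent to $\bigoplus_pR\Gamma(Z,\Omega^p)[p]$ with the de Rham differential, compatibly with products. The Chern character with values in $HP_0=H^{\rm ev}(Z,{\bf C})$ is the usual one. See [Ke2] [We] [TV].

By the $\partial\bar\partial$-lemma, $C({\rm Perf}\,S)$ is equivalent to $\bigoplus H^{a,b}(S)[a-b]$ with zero differentials. By (1.3.1), ${\cal P}^\vee$ is a perfect module over $R\otimes{\rm Perf}\,S$. So it has a Chern character in
$$HN_0(R\otimes{\rm Perf}\,S)=\bigoplus_{a,b}HN_{b-a}(R)\otimes H^{a,b}(S).$$
The functor $-\otimes_R{\cal M}$ acts only on the first tensor factor, and it takes this class to ${\rm ch}(E)$.

Since $\Omega$ is projective, the Hochschild homology $HH_j(R)$ vanishes for $j\geq2$. The complex computing $HN_j$ has a complete filtration whose quotients compute $HH_{j},HH_{j+2},\dots$. So $HN_j(R)=0$ for $j\geq2$.

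This proves the vanishing for $b-a\geq2$. The case $a-b\geq2$ follows by complex conjugation. ∎

**(4.2) The Atiyah–Bott theorem for smooth algebras.** The *pure part* of the cohomology of a smooth variety is the subring $\bigoplus_iW_iH^i$. By Deligne's theory, it is the image of the cohomology of any smooth projective compactification.

**(4.2.1) Theorem.** *Let $R$ be any smooth algebra and $Y$ a component of ${\rm Rep}_d(R)$. The pure parts of*
$$H^\bullet_{GL_d}(Y,{\bf Q}),\qquad H^\bullet(Y,{\bf Q}),\qquad H^\bullet(H_m(Y),{\bf Q})$$
*are generated, as rings, by Hodge substructures of level $\leq1$. More precisely, they are generated by the tautological classes of the algebra $\bar R$ associated by (1.2.1) to a point of $Y$.*

*Proof:* Replace $R$ by $\bar R$, which does not change $Y$. Take $H\subset X$ as in (3.1.1). For $\omega\in H^\bullet(X,{\bf Q})$ we have
$$\omega|_H=p_{H*}([\Gamma]\cdot p_X^*\omega)=p_{H*}(c_n(E)\cdot p_X^*\omega).$$
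The class $c_n(E)$ is a polynomial in the ${\rm ch}_k(E)$. Expanding these into Künneth components, we see that $\omega|_H$ is a polynomial in tautological classes. With (4.1.1), this proves the theorem for $H_m(Y)$, and hence for the open subset $Y\subset H_d(Y)$.

The variety $H_m(Y)$ is open in a vector bundle over the stack $[Y/GL_d]$, and its complement has codimension $\geq m-d+1$. So in any fixed range of degrees, and for $m\gg0$, the map $H^\bullet_{GL_d}(Y)\to H^\bullet(H_m(Y))$ is an isomorphism of mixed Hodge structures. It preserves tautological classes, which gives the equivariant statement. ∎

**(4.2.2) Remarks.** (a) The restriction to the pure part is necessary. By inverting one element of a free algebra, we obtain as ${\rm Spec}(R_{ab})$ the complement of an arbitrary hypersurface in affine space.

(b) For every open $U\subset Y$, the pure part of $H^\bullet(U,{\bf Q})$ lies in the tensor category generated by the cohomology of abelian varieties. Deligne ([De], §7) showed that the irreducible Hodge structure $H^2_{\rm prim}$ of a very general surface of degree $\geq5$ in ${\bf P}^3$ does not lie in this category. A dominant map is injective on holomorphic 2-forms. So such a surface is not even rationally dominated by a representation variety of a smooth algebra.

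## §5. Zero-cycles and the algebraization problem.

**(5.1) Lines in representation varieties.** Fix an $R$-bundle $\cal P$ on a smooth projective variety $X$, and put $G=CH^\bullet(X)\otimes{\bf Q}$. For a finite-dimensional module $M$ put
$$f(M)={\rm ch}(E_M)\in G.$$
This function is additive under direct sums and constant in families parametrized by ${\bf A}^1$.

We use a standard fact ([Vo], Ch. 10): for a family of cycles on $X$ parametrized by a smooth variety, the locus where the class in $G$ vanishes is a countable union of closed subsets.

**(5.1.1) Proposition.** *There is a constant $c$, depending only on $R$, with the following property. For every $e$, every component $Y'$ of ${\rm Rep}_e(R)$ and every $\rho\in Y'$, there is a closed subvariety of $Y'$ through $\rho$, of codimension $\leq c$, on which $f$ is constant.*

*Proof:* **Construction of lines.** Split the surjection $(R\otimes R)^g\to\Omega$. This gives derivations $D_i:R\to R\otimes R$, written $D_i(a)=D_i'(a)\otimes D_i''(a)$ with summation understood, such that
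$$da=\sum_iD_i'(a)\,dx_i\,D_i''(a).$$
For $\theta\in{\rm End}({\bf C}^e)$ define a derivation
$$\delta_{i,\theta}(a)=\rho(D_i'(a))\,\theta\,\rho(D_i''(a)).$$
These derivations span $T_\rho Y'={\rm Der}(R,{\rm End}\,{\bf C}^e)$.

Write $R=T/I$, where $T$ is free on the $x_i$. The bimodule $I/I^2$ is the kernel of $(R\otimes R)^g\to\Omega$, see [CQ], so it is finitely generated. Choose $r_1,\dots,r_s\in I$ generating it, and let $I_0$ be the ideal they generate. Then $I/I_0$ is idempotent. As in (1.2.1)(b), ${\rm Rep}_e(R)$ is open and closed in ${\rm Rep}_e(T/I_0)$.

Put $\rho_t(x_j)=\rho(x_j)+t\,\delta_{i,\theta}(x_j)$. In the expansion of $\rho_t(r_l)$, the terms of order 0 and 1 in $t$ vanish. Every higher term contains a factor $\theta\rho(a)\theta$, where $a$ lies in a finite-dimensional subspace $W\subset R$ independent of $e,\rho,\theta$. Therefore:

*if $\theta\rho(W)\theta=0$, then the whole line $\rho_t$ lies in $Y'$.*

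**Directions of the lines.** Put $w=\dim W$. Call a vector $u$ *regular* for $\rho$ if $\dim\rho(W)u$ takes its maximal value over all pairs in $Y'\times{\bf C}^e$. Define regular covectors $\ell$ similarly. Let $\rho$ lie in the dense open set where both exist.

Call $\theta=u\otimes\ell$ *admissible* if $\ell\rho(W)u=0$ and at least one of $u,\ell$ is regular. Such a $\theta$ extends to a regular function $\theta(\rho')$ near $\rho$ with $\theta(\rho')\rho'(W)\theta(\rho')=0$. For instance, if $u$ is regular, keep $u$ fixed and extend $\ell$ to a section of the bundle annihilating $\rho'(W)u$.

Let $\Psi\subset{\rm End}({\bf C}^e)$ be the orthogonal complement of the admissible $\theta$ under the trace form. For regular $u$ we have $\Psi u\subset\rho(W)u$. Hence $\dim\Psi u\leq w$ for all $u$. Likewise $\dim\ell\Psi\leq w$ for all $\ell$.

Choose $u_0$ with $\dim\Psi u_0$ maximal, and let $\Psi_0=\{z\in\Psi:zu_0=0\}$. For $z\in\Psi_0$ and any $u$, we have $zu\in\Psi(u_0+\epsilon u)$ for all $\epsilon\neq0$. Letting $\epsilon\to0$ gives $zu\in\Psi u_0$. So $z\in\Psi_0$ is determined by $\ell_1z,\dots,\ell_wz$, for any $w$ covectors separating the points of $\Psi u_0$. Thus
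$$\dim\Psi\leq w+w^2.$$
It follows that the $\delta_{i,\theta}$ with admissible $\theta$ span a subspace of codimension $\leq c=g(w+w^2)$ in $T_\rho Y'$.

Choose a basis of this subspace among the $\delta_{i,\theta}$, and move successively along the corresponding families of lines. We get a rational map from an affine space to $Y'$ which sends $0$ to $\rho$ and whose differential at $0$ has this subspace as its image. The function $f$ is constant on the image of the map, and hence on its closure. This proves the proposition for general $\rho$.

**Specialization.** The relation $f(\rho)=f(\rho')$ is a countable union of closed subsets $Z_j\subset Y'\times Y'$. Consider the set of $\rho$ such that $(\rho,\rho)\in Z_j$ and the fiber of $Z_j$ over $\rho$ has local dimension $\geq\dim Y'-c$ at that point. By semicontinuity of fiber dimension, it is closed. These countably many closed sets cover a dense open subset of $Y'$, so one of them is all of $Y'$. ∎

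**(5.2) The Albanese map.**

**(5.2.1) Theorem.** *Let $R$ be any smooth algebra, and let $X$ be a smooth projective variety stably birational to a component $Y$ of ${\rm Rep}_d(R)$. Then:*

*(a) The map ${\rm alb}_*:CH_0(X)\to CH_0({\rm Alb}\,X)$ is injective. In particular, points of $X$ with the same Albanese image are rationally equivalent.*

*(b) The algebra $H^0(X,\Omega^\bullet_X)$ is generated by 1-forms.*

*Proof:* Both statements are stable birational invariants. By (1.2.1) we may take $X$ and $\cal P$ from Theorem 3.1.1, with $m=d$, so that $Y$ is open in $X$. We may assume $n=\dim X>0$.

Extend ${\rm ch}(E)$ from $Y\times X$ to a class $\gamma\in CH^\bullet(X\times X)\otimes{\bf Q}$. It gives a homomorphism $\gamma_*:CH_0(X)\to G$ with $\gamma_*[y]=f({\cal M}_y)$ for $y\in Y$. Fix $x_0\in Y$, and normalize ${\rm alb}(x_0)=0$.

**(5.2.2) Lemma.** *There is a homomorphism $\lambda:({\rm Alb}\,X)({\bf C})\to G$ such that $\gamma_*([x]-[x_0])=\lambda({\rm alb}\,x)$ for all $x\in X$.*

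*Proof:* We follow Roitman's treatment of finite-dimensional Chow groups, cf. [Vo], Ch. 10. Let $C=\coprod C_i$ be a smooth projective curve with a map to $X$ such that the image of each $C_i$ meets $Y$. Put $J(C)=\prod{\rm Jac}(C_i)$. The kernel of $\gamma_*:J(C)\to G$ is a subgroup and a countable union of closed subsets. So it is a countable union of translates of an abelian subvariety $B_C$.

We claim that ${\rm codim}\,B_C\leq c$. Let $C_i^\circ\subset C_i$ be the preimage of $Y$, and let $h_i$ be the genus of $C_i$. The variety $\prod(C_i^\circ)^{h_i}$ maps to some ${\rm Rep}_e(R)$ by direct sum. By (5.1.1) and the smoothness of ${\rm Rep}_e(R)$, each of its points lies on a subvariety of codimension $\leq c$ on which $f$ is constant. The Abel–Jacobi map from this variety to $J(C)$ is dominant and generically finite. Since $f$ is additive, the claim follows.

Choose $C$ such that $A=J(C)/B_C$ has the largest possible dimension. Let $\kappa:A\to G$ be the induced homomorphism; its kernel is countable. For any other curve $C'$, the map $A\to J(C\sqcup C')/B_{C\sqcup C'}$ has finite kernel, so it is surjective. Hence $\gamma_*J(C')\subset\kappa(A)$. As every $x$ can be joined to $x_0$ by a curve, the set
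$$\{(x,a)\in X\times A:\ \gamma_*([x]-[x_0])=\kappa(a)\}$$
surjects onto $X$.

This set is a countable union of closed subsets, with countable fibers over $X$. So it contains a subvariety finite and surjective over $X$, of some degree $N$. Summing over its fibers gives a rational map, hence a morphism, $\alpha:X\to A$. For $x$ in a dense open set we have $\kappa(\alpha(x))=N\gamma_*([x]-[x_0])$.

Let $\bar\alpha:{\rm Alb}\,X\to A$ be the homomorphism induced by $\alpha$. Every zero-cycle can be moved into that open set, so $\lambda=N^{-1}\kappa\bar\alpha$ has the required property. ∎

We return to the theorem. The homomorphism $\lambda$ is given by a correspondence. To see this, take a curve $C\to X$ whose Jacobian surjects onto ${\rm Alb}\,X$, and split this surjection up to isogeny. Pull back a Poincaré divisor to ${\rm Alb}\,X\times C$, push it forward to ${\rm Alb}\,X\times X$, and compose with $\gamma$. After division by an integer, we get $\Lambda\in CH^\bullet({\rm Alb}\,X\times X)\otimes{\bf Q}$ whose restriction to $\{a\}\times X$ is $\lambda(a)$.

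Let $\Pi$ be the universal polynomial expressing $c_n$ through the components of the Chern character. Put
$$\Phi=\Pi(\gamma_*[x_0]+\Lambda)\in CH^n({\rm Alb}\,X\times X)\otimes{\bf Q}.$$
Restriction to a fiber is a ring homomorphism. So for $y\in Y$, Lemma 5.2.2 and Theorem 3.1.1 give
$$\Phi_*[{\rm alb}\,y]=\Pi(\gamma_*[y])=c_n(E_{{\cal M}_y})=[y].$$
The points of $Y$ generate $CH_0(X)$. Therefore $\Phi_*\circ{\rm alb}_*={\rm Id}$ on $CH_0(X)\otimes{\bf Q}$.

So the kernel of ${\rm alb}_*$ consists of torsion cycles of degree 0 with trivial sum in ${\rm Alb}\,X$. Such cycles vanish by Roitman's theorem [Ro]. This proves (a).

A correspondence acting as zero on $CH_0\otimes{\bf Q}$ acts as zero on holomorphic forms ([BS]; [Vo], Ch. 10). So ${\rm alb}^*\circ\Phi^*={\rm Id}$ on $H^0(X,\Omega^p_X)$, which proves (b). ∎

**(5.3) Non-algebraic NC-manifolds.** Taking $d=1$ in Theorem 5.2.1, we obtain the following.

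**(5.3.1) Corollary.** *Let $X$ be a smooth projective variety carrying a holomorphic form which is not a polynomial in holomorphic 1-forms. Then no smooth affine variety stably birational to $X$ has an algebraic NC-smooth thickening.*

This applies to K3 surfaces, to all simply connected Calabi–Yau and hyperkähler varieties of positive dimension, and to smooth hypersurfaces of degree $\geq n+2$ in ${\bf P}^{n+1}$, $n\geq2$.

Abelian varieties satisfy the conclusions of Theorem 5.2.1, and they have global thickenings [PT]. For them the diagonal gives a finer obstruction.

**(5.3.2) Theorem.** *An abelian variety $A$ which is birational to a component of some ${\rm Rep}_d(R)$ is isomorphic to its dual.*

*Proof:* Keep $X$, $\gamma$ and $\Pi$ as above, now working in cohomology, and choose $\gamma_1$ integral. The space $H^{p,0}(X)$ injects into $H^p(Y)$. So (4.1.1) shows that $\gamma_k$ has no component in $H^{p,0}\otimes H^{k-p,k}$ for $p\geq2$.

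The class of the diagonal and $\Pi(\gamma)$ agree on $Y\times X$. Hence they have the same component $\Delta'$ in $H^{n,0}\otimes H^{0,n}$. By the vanishing just noted, only the term $\gamma_1^n/n!$ of $\Pi(\gamma)$ contributes to it. Thus $\Delta'=P'^{\,n}/n!$, where $P'$ is the component of $\gamma_1$ in $H^{1,0}\otimes H^{0,1}$.

The class $P=P'+\overline{P'}$ lies in $H^1(A,{\bf Z})\otimes H^1(A,{\bf Z})$ and defines a homomorphism from $A$ to its dual. The degree of this homomorphism is
$$\Bigl|\int_{A\times A}{P^{2n}\over(2n)!}\Bigr|=\Bigl|\int_{A\times A}\Delta'\cdot\overline{\Delta'}\Bigr|=h^{n,0}(A)=1.\qquad∎$$

**(5.3.3) Remark.** Free products of coordinate rings of curves give all products of curves as ${\rm Spec}(R_{ab})$. So the Albanese variety cannot be removed from Theorem 5.2.1. Our conditions are necessary ones, and we do not claim that they are sufficient. In particular, we do not know whether the general fiber of $X$ over its Albanese image is always rationally connected.
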